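# Absence of Saturation for Transverse Velocity Differences in Randomly Advected Turbulence

Claude

*Autonomous unpublished manuscript*

**Abstract.** The moments of transverse velocity differences are studied, without any closure, for the stirred three-dimensional Navier–Stokes equations with a weak, rough, energy-conserving random advection. It is proved that all moments beyond a finite order diverge as a power of the Reynolds number, at every separation. This holds even if the advection itself vanishes as a small power of the viscosity. The cause is the pressure, which allows a volume-preserving flow to concentrate energy. For the passive vector with pressure, the limiting distribution is shown to have a finite variance, with the dimensional exponent, and infinite high moments. Bounds on exponents and amplitudes are also obtained for smoother advection, up to the Kolmogorov value.

---

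The high moments of velocity differences in turbulence depart strongly from Kolmogorov's 1941 prediction. By modelling the pressure and dissipation terms, Yakhot [1] obtained a closed equation for the probability density of transverse differences. It gives finite moments of all orders, with exponents

$$\xi_n=\frac{(1+3\beta)\,n}{3(1+\beta n)}\tag{1}$$

that saturate as $n\to\infty$. Saturation has since been supported by further closures, simulations and experiments [2]–[4]. It is also expected for a scalar in Kraichnan's white-in-time flow [5], [6].

Few such statements have been proved. Anomalous scaling is established in certain shell models [7] and, recently, for a scalar in a self-similar flow [8]. Neither problem contains a pressure. For the passive vector with pressure, the second moment is solvable and higher exponents are known perturbatively [9]. Here we treat the pressure, the viscosity and the Navier–Stokes nonlinearity exactly, in the presence of a Kraichnan advection. We find that the saturation in (1) does not survive this perturbation, however weak it is.

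Let $u$ be solenoidal, with zero mean, on the torus $(\mathbb R/2\pi\mathbb Z)^3$, and let

$$du+\sigma\,\mathbb P(u\cdot\nabla u)\,dt+\sum_m L_mu\circ dW_m=\nu\nabla^2u\,dt+df,\qquad L_m=\mathbb P\,v_m\cdot\nabla .\tag{2}$$

The Leray projector $\mathbb P$ accounts for the pressure. The case $\sigma=1$ is the Navier–Stokes fluid and $\sigma=0$ is the passive vector. The force is fixed, solenoidal, homogeneous, Gaussian and white in time. It acts on finitely many modes and supplies power $\varepsilon>0$. The Brownian motions $W_m$ are independent of each other and of the force. The $v_m$ are solenoidal sine and cosine modes with

$$C(z)=\sum_m v_m(x+z)\otimes v_m(x)=\kappa\sum_{q\ne0}|q|^{-3-2\alpha}\,\Pi_q\,e^{iq\cdot z},\tag{3}$$

where $\Pi_q$ projects onto $q^\perp$, $0<\alpha<1$ and $0<\kappa\le1$. The advection does no work, and its total diffusivity $C(0)$ is $O(\kappa)$.

For $\nu>0$, a *steady state* is a law for $u$ with $E\|u\|_{L^2}^{2+\sigma}<\infty$, with mean dissipation at most $\varepsilon$, and with

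$$E\Big[F'(b)\Big(2\sigma\!\int u_iu_j\partial_i\phi_j+2\nu(u,\nabla^2\phi)+\sum_m(u,L_m^2\phi)\Big)+F''(b)\Big(\sum_m(u,L_m\phi)^2+Q\Big)\Big]=0 .\tag{4}$$

Here $b=(u,\phi)$ for any solenoidal $\phi\in C^2$, the function $F\in C^2$ has bounded $F'$ and $F''$, and $Q\ge0$ is the variance rate of $(f,\phi)$. For $\nu=0$ we keep the moment condition and require only that the left side of (4) be $\le0$ for convex $F$.

Steady states with $\nu>0$ exist by the usual Galerkin construction [10]. Indeed, the truncated $L_m$ remain skew-symmetric. The energy balance therefore gives tightness in $L^2$ and bounds all moments of $\|u\|_{L^2}$, so (4) passes to the limit. We assume neither uniqueness nor regularity.

Brackets $\langle\cdot\rangle$ denote the average over the ensemble and over $x$, and $\|g\|_n=\langle|g|^n\rangle^{1/n}$. Let $\Delta v$ be the part of $u(x+z)-u(x)$ perpendicular to $z$. Averaging also over the sphere $|z|=r$, put

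$$S_n(r)=\langle|\Delta v|^n\rangle,\qquad \xi_n=\liminf_{r\to0}\frac{\ln S_n(r)}{\ln r}.$$

**Theorem 1.** *Let $\sigma=1$ and $\alpha<1/2$, or let $\sigma=0$ and $\alpha<1$. There are $N=N(\alpha)$, and $\theta,\nu_0>0$ depending on $\alpha$ and the force, with the following property. Every steady state with $0<\nu<\nu_0$ and $\nu^\theta<\kappa\le1$ satisfies*

$$S_n(r)^{1/n}\ge c(r)\,\kappa\,\nu^{-\theta}\qquad\text{for all } n\ge N,\ r>0,\tag{5}$$

*where $c(r)>0$ depends only on $r$.*

In particular the moments diverge when $\kappa=\nu^{\theta/2}$, although the advection then disappears together with the viscosity.

**Theorem 2.** *Consider a steady state with $\nu=0$ and $\xi_2>0$.*

*(a) For $\sigma,\alpha$ as in Theorem 1, $S_N(r)=\infty$ for every $r>0$. Hence $V^{N+1}\,{\rm Prob}(|\Delta v|>V)$ is unbounded as $V\to\infty$.*

*(b) For $\sigma=1$ and $1/2\le\alpha<2/3$, we have $\lim_{n\to\infty}\xi_n/n\le2\alpha-1<1/3$.*

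*(c) For $\sigma=1$ and $\alpha=2/3$, we have $\limsup_{r\to0}r^{-1/3}S_n(r)^{1/n}\ge c\kappa n$ for all large $n$, with an absolute $c>0$.*

**Theorem 3.** *Let $\sigma=0$ and fix $\kappa$. Every sequence of steady states with $\nu\to0$ has a subsequence converging in law in $L^2$. The limit is a steady state with $\nu=0$ and $\xi_2=2-2\alpha$, so Theorem 2(a) applies to it.*

We begin with kinematics. Write $u=\sum_\lambda u_\lambda$, $\lambda\in2^{\mathbb Z}$, for a smooth radial Littlewood–Paley decomposition, with $u_\lambda$ supported on $|k|\sim1/\lambda$. Set $H=1-\alpha/2$ and

$$B_n(\lambda)=\|u_\lambda\|_n,\qquad M_n(\ell)=\sum_\lambda\min\{1,(\ell/\lambda)^H\}\,B_n(\lambda).$$

Constants in $\lesssim$ are independent of $n,\nu,\kappa$ and the state. Bernstein's inequality gives

$$\|u(\cdot+z)-u\|_n\lesssim(1+|z|/\ell)^H M_n(\ell).\tag{6}$$

Transverse differences control both $B_n$ and the velocity itself:

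$$B_n(\lambda)\lesssim S_n(\lambda)^{1/n},\qquad \|u\|_n\le C_r\,S_n(r)^{1/n}.\tag{7}$$

To see this, let $T_ru$ be the average of $-\Delta v$ over $|z|=r$, so that $\|T_ru\|_n\le S_n(r)^{1/n}$. On solenoidal fields $T_r$ has the symbol $t(r|k|)$, where

$$t(s)=\tfrac14\int_{-1}^1(1+\mu^2)(1-\cos s\mu)\,d\mu .$$

This function is smooth and positive for $s>0$. Dividing by it on an annulus proves the first inequality.

Next, $t(s)=2/3+O(1/s)$. With $J=I-\frac32T_r$ we have $u=\frac32(I+J+J^2+J^3)T_ru+J^4u$. The Fourier coefficients of $J^4u$ are at most $C_r|k|^{-4}\|T_ru\|_{L^1}$, which is summable. This proves the second inequality.

We now derive an exact, Galilean-invariant equation for smoothed velocity differences. For a field $\Phi$ of zero mean write

$$b[\Phi](x)=\int u(x+z)\cdot\Phi(z)\,dz .$$

Apply (4) to $\phi(\cdot-x)$, put $b=b[\phi]$, and average over $x$. Let $D=C-C(0)$, and let $\Gamma$ be the Green function of $\nabla^2$. Three terms need rearranging.

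First, $(u,L_m\phi(\cdot-x))=r_m-v_m\cdot\nabla b$, where

$$r_m(x)=\int u(x+z)\cdot\big[(v_m(x+z)-v_m(x))\cdot\nabla\phi(z)\big]dz .$$

The vector $\sum_m v_m^ir_m=b[D^{ij}\partial_j\phi]$ has divergence $-b[D^{ij}\partial_i\partial_j\phi]$, because $\partial_iD^{ij}=0$. Integration by parts in $x$ gives

$$\Big\langle F''\sum_m(r_m-v_m\cdot\nabla b)^2\Big\rangle=\Big\langle F''\sum_m r_m^2\Big\rangle-\Big\langle F'\,b\big[(2D^{ij}+C^{ij}(0))\partial_i\partial_j\phi\big]\Big\rangle .$$

Second, inserting $\mathbb P=I-\nabla\nabla\Gamma*$ between the two advections gives

$$\sum_mL_m^2\phi=C^{ij}(0)\partial_i\partial_j\phi-\mathbb P\big[(D^{ij}\nabla\nabla\Gamma)*\partial_i\partial_j\phi\big].$$

The $C(0)$ part of the convolution vanishes because $\nabla\cdot\phi=0$.

Third, with $\delta u=u(x+z)-u(x)$, the nonlinear integral equals $\mathcal N-u\cdot\nabla b$, where $\mathcal N=\int\delta u_i\,\delta u_j\,\partial_i\phi_j\,dz$. Incompressibility gives $\langle F'(b)\,u\cdot\nabla b\rangle=0$.

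The terms containing $C(0)$ cancel, and we obtain

$$\Big\langle F''(b)\Big(\sum_m r_m^2+Q\Big)\Big\rangle=\Big\langle F'(b)\big(b[\Psi]-2\nu\, b[\nabla^2\phi]-2\sigma\mathcal N\big)\Big\rangle,\tag{8}$$

$$\Psi=(D^{ij}\nabla\nabla\Gamma)*\partial_i\partial_j\phi+2D^{ij}\partial_i\partial_j\phi .$$

For $\nu=0$ and convex $F$, equality is replaced by $\le$.

Equation (8) is the weak form of the stationary equation for the density of $b$. For $F=|b|^n$ its left side carries one more factor of $n$ than its right side. We shall deduce that high moments are almost unchanged when $\phi$ is advected, unless the nonlinearity is strong. The next lemma shows that the pressure forbids such an invariance.

Put $\gamma(\lambda)=\max\{\lambda^{-1/2},\lambda^H\}$ and

$$[\Phi]=\sum_\lambda\gamma(\lambda)\,\|\tilde\Phi_\lambda\|_{L^1},$$

where the tilde denotes a wider annular filter, equal to one on the support of the original filter. For $\Phi$ of zero mean, on $\mathbb R^3$ or on a torus of any size,

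$$\|\tilde\Phi_\lambda\|_{L^1}\lesssim\min\Big\{\lambda\|\nabla\Phi\|_{L^1},\int\min(1,|z|/\lambda)\,|\Phi|\Big\},\qquad [\Phi]\lesssim\int\big(|z|^{(1+H)/2}|\Phi|+|\nabla\Phi|\big).\tag{9}$$

Let $X$ be the Banach space of solenoidal fields on $\mathbb R^3$ with norm

$$\|\phi\|_X=\|\phi\|_{W^{5,2}}+\sum_{j\le3}\sup_z\,(1+|z|)^{4+j}|\nabla^j\phi(z)| .$$

These fields have zero mean and satisfy $[\phi]\lesssim\|\phi\|_X$. Let $X_e$ be the subspace of fields that are axisymmetric about the axis $\mathbb Re$, where $|e|=1$.

Take a smooth axisymmetric function $\Omega$ with compact support off the axis. The field $v=\Omega\,e\times z$ is solenoidal, and for $\phi\in X_e$,

$$K_\Omega\phi:=\mathbb P(v\cdot\nabla\phi)=\mathbb P(\Omega\,e\times\phi).$$

The operator $K_\Omega$ is bounded on $X_e$. It loses no derivative, and $v\cdot\nabla\phi$ has compact support and zero mean, so its projection has the required decay.

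**Lemma.** *Let $p$ be a seminorm with $p(\Phi)\le[\Phi]$ and $p(a*\Phi)\le\|a\|_{L^1}\,p(\Phi)$ for scalar $a$. Suppose that $p(e^{sK_\Omega}\phi)=p(\phi)$ for all $e$, $\Omega$, $s\in\mathbb R$ and $\phi\in X_e$. Then $p(\nabla\times A)=0$ for every Schwartz field $A$.*

*Proof.* Consider the bounded operators whose one-parameter groups preserve a continuous seminorm. By the Lie product and commutator formulas, they form a norm-closed Lie algebra. So the groups generated by the commutators $[K_{\Omega_1},K_{\Omega_2}]$ preserve $p$.

Use cylindrical coordinates about $e$, with radius $R$ and angle $\vartheta$. Let $Y\subset X_e$ be the closed subspace of swirls $g\,e_\vartheta$. We have

$$K_{\Omega_2}(g e_\vartheta)=-\Omega_2\,g\,e_R+\nabla q,\qquad q=\Gamma*\nabla\cdot(\Omega_2\,g\,e_R).$$

If $\Omega_1$ and $\Omega_2$ have disjoint supports, only the pressure term survives the next step:

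$$K_{\Omega_1}K_{\Omega_2}(ge_\vartheta)=\Omega_1\,\partial_Rq\;e_\vartheta .$$

Thus the commutator preserves $Y$, and acts there by

$$g\mapsto\int\tau(z,z')\big[\Omega_1(z)\Omega_2(z')-\Omega_2(z)\Omega_1(z')\big]g(z')\,dz' .\tag{10}$$

Here $\tau$ is the azimuthal average of $e_R(z)\cdot\nabla\nabla\Gamma(z-z')\,e_R(z')$. It is a smooth symmetric function of two distinct circles around the axis.

For every circle $\mathcal C_2$ there is another circle $\mathcal C_1$ with $\tau(\mathcal C_1,\mathcal C_2)\neq0$. Indeed, the function $\oint_{\mathcal C_2}e_R(z')\cdot\nabla\Gamma(z-z')\,d\vartheta'$ is nonzero on the axis and tends to zero at infinity. Its radial derivative therefore cannot vanish along a whole radial half-line missing $\mathcal C_2$.

Choose disjoint tubes $U_1,U_2$ around these circles, with $\tau$ bounded away from zero on $U_1\times U_2$. Let $g_j\in C_c^\infty(U_j)$ be axisymmetric with unit $L^2$ norm. The function $g_1(z)g_2(z')/\tau(z,z')$ is a $C^5$ limit of finite sums of products $\Omega_1(z)\Omega_2(z')$ with $\Omega_j$ supported in $U_j$. Hence

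$$g\mapsto g_1\,(g_2,g)-g_2\,(g_1,g)$$

is a norm limit on $Y$ of sums of operators (10). Its group preserves $p$ and rotates $g_2$ into $g_1$. Therefore $p(g_2e_\vartheta)=p(g_1e_\vartheta)$.

Now take for $g_1$ a bump in a tube of thickness $\delta$. Then $\|g_1\|_{L^1}\lesssim\delta$ and $\|\nabla g_1\|_{L^1}\lesssim1$, so (9) gives

$$p(g_2e_\vartheta)\le[g_1e_\vartheta]\lesssim\sum_\lambda\gamma(\lambda)\min\{\lambda,\delta,\delta/\lambda\}\lesssim\delta^{1/2}\to0 .$$

By a partition of unity, $p$ vanishes on all smooth swirls compactly supported off the axis.

One such swirl is $\nabla\times(\chi e)$, for any axisymmetric $\chi\in C_c^\infty$ supported off the axis. Consequently $p(\nabla\times((a*\chi)e))=0$ for Schwartz $a$. Letting $\chi$ run through an approximate identity gives $p(\nabla\times(ae))=0$. Summing over three axes completes the proof. ∎

We apply the lemma at special scales, analogous to Pólya peaks [11]. Call a dyadic $\ell$ an *$n$-peak* if $0<B_n(\ell)<\infty$ and $B_n(\lambda)\le\gamma(\lambda/\ell)B_n(\ell)$ for all $\lambda$.

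Suppose $B_n$ is bounded and $B_n(\lambda_0)>0$. Then $B_n(\lambda)/\gamma(\lambda/\lambda_0)$ attains its maximum at some $\ell$. Since $\gamma(ab)\le\gamma(a)\gamma(b)$, this $\ell$ is an $n$-peak, and

$$B_n(\ell)\ge\gamma(\ell/\lambda_0)\,B_n(\lambda_0).\tag{11}$$

**Proposition.** *There are $n_0\ge3$ and $\ell_0,c_0>0$, depending only on $\alpha$, with the following property. In any steady state, every $n$-peak with $n\ge n_0$, $\ell\le\ell_0$ and $\nu\le\kappa\ell^{2\alpha}$ satisfies*

$$\sigma M_{2n}(\ell)^2\ge c_0\,n\,\kappa\,\ell^{2\alpha-1}B_n(\ell).\tag{12}$$

*For $\sigma=0$ this means that no such peak exists.*

*Proof.* Otherwise there is a sequence of states and peaks, indexed by $i$, with $n\to\infty$, $\ell\to0$, $\nu\le\kappa\ell^{2\alpha}$ and

$$Z:=\frac{\sigma M_{2n}(\ell)^2}{\kappa\,\ell^{2\alpha-1}B_n(\ell)}=o(n).$$

Measure length in units of $\ell$, velocity in units of $B_n(\ell)$, and time in units of $\ell^{2-2\alpha}/\kappa$. The torus now has side $2\pi/\ell$ and the viscosity is at most one. The spectrum in (3) becomes $\ell^3|q|^{-3-2\alpha}\Pi_q$, with $q\in\ell\mathbb Z^3$. Moreover $B_n(1)=1$ and $B_n\le\gamma$.

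Test fields on $\mathbb R^3$ act through their periodizations, and periodization commutes with $\mathbb P$. On either domain, Minkowski's inequality gives

$$p_i(\Phi):=\|b[\Phi]\|_n\le[\Phi].\tag{13}$$

*Step 1: the right side of (8).* The periodization of $\phi\in X$ obeys the same pointwise bounds as $\phi$, up to a constant, with $|z|$ the distance on the torus. Summing the spectrum over smooth dyadic shells, and using that it is even, gives $|\nabla^jD|\lesssim|z|^{2\alpha-j}$ for $j\le2$. Hence

$$|\nabla^j(D\,\nabla\nabla\Gamma)|\lesssim|z|^{2\alpha-3-j}.$$

Split this kernel smoothly at $|z|\sim1$. The inner part has bounded $L^1$ norm, and so do the second derivatives of the outer part. Move the two derivatives from $\phi$ onto the outer part. Then (9) gives $[\Psi]+[\nabla^2\phi]\lesssim\|\phi\|_X$.

By (6) and $\int(1+|z|)^{2H-5}dz<\infty$, the rescaled nonlinear term has $L^n$ norm $\lesssim Z\|\phi\|_X$.

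Take $F=|b|^n$ in (8), approximating $F''$ from below by nonnegative functions of compact support. Drop $Q$ and use Hölder's inequality. The result is

$$\Big\langle|b|^{n-2}\sum_m r_m^2\Big\rangle\lesssim\frac{1+Z}{n-1}\,\|\phi\|_X\,\|b\|_n^{n-1}.\tag{14}$$

*Step 2: invariance.* Fix $v=\Omega\,e\times z$. Each translate $v(\cdot-x)$ of its periodization can be written as $\sum_m c_m(x)v_m$. Here $\sum_m c_m^2$ is a constant times a Riemann sum for $\int|q|^{3+2\alpha}|\hat v|^2dq$, and is therefore bounded.

Since $v(0)=0$, we have $\sum_m c_mr_m=b[v\cdot\nabla\phi]$, with $\phi$ periodized. So $b[v\cdot\nabla\phi]^2\le C_v\sum_m r_m^2$. On the support of $v$, the periodic images of $\phi$ contribute $O(\ell^5)$ to its first two derivatives. By (9) and (13), $b[v\cdot\nabla\phi]$ thus differs from $b[K_\Omega\phi]$ by $O(\ell^5)$ in $L^n$.

Put $\phi_s=e^{sK_\Omega}\phi$ and $b=b[\phi_s]$, for $s$ in a bounded interval. The function $p_i(\phi_s)$ is Lipschitz in $s$. Wherever it is nonzero, the Cauchy–Schwarz inequality and (14) give

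$$\Big|\frac{d}{ds}p_i(\phi_s)\Big|\le\frac{\langle|b|^{n-1}|b[K_\Omega\phi_s]|\rangle}{\|b\|_n^{n-1}}\le\bigg(\frac{C_v\langle|b|^{n-2}\sum r_m^2\rangle}{\|b\|_n^{n-2}}\bigg)^{1/2}+O(\ell^5)\longrightarrow0,$$

uniformly in $s$.

*Step 3: contradiction.* The seminorm $p=\limsup_ip_i$ now satisfies the hypotheses of the lemma. Each component of the band $u_\lambda$ with $\lambda=1$ equals $b[\nabla\times A]$ for a fixed Schwartz field $A$. Hence $B_n(1)\to0$, whereas $B_n(1)=1$. ∎

To use (12) we need some activity at small scales, and the energy flux supplies it. Take $F=b^2$ in (4), which the moment condition permits, and sum over Fourier modes with a radial weight $w(k)\ge0$. The random advection contributes $\kappa\sum_kE\,\hat u(k)^*G_w(k)\hat u(k)$ to the balance of $\sum_k w|\hat u|^2$, where

$$G_w(k)=\sum_{p\ne0,k}\frac{|k\times p|^2}{|p-k|^{5+2\alpha}}\,\big(w(p)-w(k)\big)\,\Pi_k\Pi_p\Pi_k .\tag{15}$$

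Let $w=\chi(\rho k)^2$, where $\chi$ is a smooth cutoff equal to one near the origin. Then

$$|G_w(k)|\lesssim\rho^{2\alpha-2}\min\{1,\rho^2|k|^2\}.$$

For $|k|\gg1/\rho$ this is immediate, since only $|p|\lesssim1/\rho$ contribute. For $|k|\lesssim1/\rho$, write $p=k+q$ and pair $q$ with $-q$ when $|q|\le|k|/2$. The sum is then $\lesssim|k|^2\sum_q|q|^{-3-2\alpha}\min\{1,\rho^2|q|^2\}\lesssim|k|^2\rho^{2\alpha}$.

The nonlinear flux is $\lesssim M_3(\rho)^3/\rho$, by the commutator identity of Constantin, E and Titi [12] together with (6). For small $\rho$ the force contributes $2\varepsilon$. Thus

$$\varepsilon\lesssim(\kappa\rho^{2\alpha-2}+\nu\rho^{-2})\,M_2(\rho)^2+\sigma\rho^{-1}M_3(\rho)^3.\tag{16}$$

If $\nu\le\kappa\rho^{2\alpha}$, and either $\sigma=0$ or $\alpha\le2/3$, it follows that

$$M_3(\rho)\gtrsim\rho^{1-\alpha}.\tag{17}$$

We now iterate (12), doubling the order at each step. Define

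$$h_0=1-\alpha,\qquad h_{k+1}=\tfrac12(h_k+2\alpha-1),\qquad\text{so that}\quad h_k\to2\alpha-1 .$$

For $\sigma=1$ and $\alpha<1/2$, let $k_*$ be the first index with $h_{k_*}<0$. For $\sigma=0$ let $k_*=1$. Set $N=2^{k_*+1}n_0$.

*Proof of Theorem 1 and Theorem 2(a).* By (7), Theorem 1 follows if $\max\{1,\|u\|_N\}\ge\kappa\nu^{-\theta}$ for some $\theta>0$, all small $\nu$ and all $\kappa\le1$. Suppose this fails. Then along a sequence $\nu\to0$,

$$\max\{1,\|u\|_N\}/\kappa\le\nu^{-\delta},\qquad\delta\to0^+ .$$

With $\Lambda=\ln(1/\nu)$, define $\rho$ by $\ln(1/\rho)=\max\{\delta^{1/2}\Lambda,\Lambda^{1/2}\}$. Then $\nu$ is smaller than every power of $\rho$, while $1/\kappa$, $\|u\|_N$ and $\Lambda$ are all at most $\rho^{-o(1)}$. The dissipation bound gives $B_2(\lambda)\lesssim\lambda/\eta$, with $\eta=\nu^{1/2}$.

If instead Theorem 2(a) fails, then $\|u\|_N<\infty$ by (7). In this case keep the state fixed, let $\rho\to0$ and put $\eta=1$. Since $\xi_2>0$, $B_2(\lambda)$ decays as a positive power of $\lambda$.

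In both cases, interpolation between the orders $2$ and $N$ gives an $s>0$ such that

$$B_n(\lambda)\le\rho^{-o(1)}\min\{1,(\lambda/\eta)^s\},\qquad 2\le n\le N/2 .$$

Also $B_n(\lambda)=0$ for large $\lambda$, and $\ln(1/\eta)\le\rho^{-o(1)}$. For these orders we therefore have:

(i) $M_n(\ell)\le\rho^{-o(1)}$ for all $\ell$.

(ii) If $B_n(\lambda)\ge\rho^{O(1)}$, then $\lambda\ge\eta\rho^{O(1)}$. Since $\alpha<1$, this implies $\nu\le\kappa\lambda^{2\alpha}$.

(iii) If $M_n(\ell)\ge\rho^{O(1)}$, then one term of its defining sum is at least $\rho^{o(1)}M_n(\ell)$. Indeed, scales below some $\eta\rho^{O(1)}$ are negligible, and only $\rho^{-o(1)}$ other scales contribute.

Consider the assertion

$$(\mathrm A_k):\qquad M_n(\ell)\ge\rho^{o(1)}\ell^{h_k}\ \text{ for } n=2^kn_0 \text{ and some }\ell\text{ with }\ln(1/\ell)\asymp\ln(1/\rho).$$

By (17), $(\mathrm A_0)$ holds with $\ell=\rho$. Assume $(\mathrm A_k)$ for some $k<k_*$, and write $h=h_k\in[0,H)$.

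By (iii), some $\lambda_0$ has $B_n(\lambda_0)\ge\rho^{o(1)}\ell^h\max\{1,(\lambda_0/\ell)^H\}$. By (11) there is an $n$-peak $\ell'$ with

$$B_n(\ell')\ge\rho^{o(1)}\ell^h\max\{1,(\ell'/\ell)^H\}\ge\rho^{o(1)}\max\{\ell,\ell'\}^h .\tag{18}$$

By (i), $\ell'^H\le\rho^{-o(1)}\ell^{H-h}$, so $\ell'$ is at most a positive power of $\rho$. By (ii), $\nu\le\kappa\ell'^{2\alpha}$. The proposition therefore applies at $\ell'$. For $\sigma=0$ this is already a contradiction. For $\sigma=1$ it gives

$$M_{2n}(\ell')^2\ge\rho^{o(1)}\,\ell'^{\,2\alpha-1}\max\{\ell,\ell'\}^h .\tag{19}$$

We also have $\ell'\ge\rho^{O(1)}$. For $\nu=0$ this is (ii). For $\nu>0$ it follows from (19), (i) and $2\alpha-1<0$. Hence (19) implies $(\mathrm A_{k+1})$.

We arrive at $(\mathrm A_{k_*})$, which contradicts (i) because $h_{k_*}<0$. Finally, a bound on $V^{N+1}{\rm Prob}(|\Delta v|>V)$ would make $S_N$ finite, which proves the statement about the tail. ∎

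*Proof of Theorem 2(b),(c).* If some $\|u\|_n$ is infinite, both statements follow from (7). So assume all are finite.

In case (b) every $h_k$ lies in $(0,H)$, and the induction above, with $N$ arbitrarily large, proves every $(\mathrm A_k)$. Suppose $\xi_n/n>h_k$ for $n=2^kn_0$. Then (7) gives $M_n(\ell)=O(\ell^{h'})$ for some $h'\in(h_k,H)$, contradicting $(\mathrm A_k)$. Since $\xi_n/n$ is nonincreasing, (b) follows.

In case (c) put $a_n=\limsup_{\lambda\to0}\lambda^{-1/3}B_n(\lambda)$. This is nondecreasing in $n$, and we may assume it is always finite. Since $H>1/3$,

$$\limsup_{\ell\to0}\ell^{-1/3}M_n(\ell)\lesssim a_n ,$$

and (17) then gives $a_3>0$.

Apply (11) along scales $\lambda_0\to0$ that realize $a_n$. The resulting peaks tend to zero, because $B_n$ is bounded and $H>1/3$. They satisfy $B_n(\ell)\ge(a_n-o(1))\ell^{1/3}$. So (12) gives $a_{2n}^2\ge4c\,n\kappa\,a_n$ for $n\ge n_0$, with an absolute $c>0$.

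Thus $y_n=a_n/(n\kappa)$ obeys $y_{2n}\ge(c\,y_n)^{1/2}$, and $\liminf_k y_{2^kn_0}\ge c$. Monotonicity of $a_n$ and (7) give (c). ∎

It remains to construct the inviscid states of the passive vector. We use a negative Sobolev weight, as has been done for scalars [13].

*Proof of Theorem 3.* Fix $0<a<\min\{1,2-2\alpha\}$ and put $w_1=|k|^{-a}$. The matrix $|k|^{a+2\alpha-2}G_{w_1}(k)$ is a Riemann sum. Its singularity at $p=k$ is integrable once $k+q$ is paired with $k-q$. As $|k|\to\infty$ it equals $I\,\Pi_k+o(1)$, uniformly in $e=k/|k|$, where

$$I={\rm p.v.}\!\int\mathcal W(p)\,(|p|^{-a}-1)\,dp,\qquad \mathcal W(p)=\frac{|e\times p|^2}{|p-e|^{5+2\alpha}}\;\frac{1+(e\cdot p)^2/|p|^2}{2}.$$

In the principal value we may exclude the inversion-invariant set $|p-e|^2<\delta^2|p|$ instead of a ball, at a cost $O(\delta^{2-2\alpha})$. The inversion $p\mapsto p/|p|^2$ then gives

$$I=\int_{|p|>1}\mathcal W(p)\,(|p|^{-a}-1)\,(1-|p|^{a+2\alpha-5})\,dp<0 .$$

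So $G_{w_1}(k)\le-c|k|^{2-2\alpha-a}\Pi_k$ for $|k|\ge K$, with some $K\ge1$.

For the low modes put

$$w_2=K^{-a}-\delta\exp\big(\Lambda\min\{|k|^2,9K^2\}\big).$$

Each $k$ with $0<|k|\le2K$ has a lattice neighbour $p$ with $|k|<|p|\le3K$, $p\cdot k>0$ and $p\times k\ne0$. For large $\Lambda$ its term dominates all positive terms in (15). Hence $G_{w_2}(k)$ is negative definite on $k^\perp$ for these $k$.

Choose $\delta$ so small that $w_2>(2K)^{-a}$, and let $w=\min\{w_1,w_2\}$. Then $w=w_2$ for $|k|\le K$ and $w=w_1$ for $|k|\ge2K$. Wherever $w(k)=w_j(k)$ we have $G_w(k)\le G_{w_j}(k)$. So $G_w(k)\le-c|k|^{2-2\alpha-a}\Pi_k$ for all $k\ne0$.

For $\nu>0$ the balance with this weight converges absolutely, since the mean dissipation is finite. The viscous term has the favourable sign, and we obtain, uniformly in $\nu$,

$$\kappa\sum_k|k|^{2-2\alpha-a}E|\hat u(k)|^2\le C_a\,\varepsilon .\tag{20}$$

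This gives tightness in $L^2$. In (4) the terms with $F'$ are uniformly integrable, and for convex $F$ the terms with $F''$ are continuous and nonnegative. By Fatou's lemma every limit is a steady state with $\nu=0$, and it satisfies (20) for every $a$. Hence $\xi_2\ge2-2\alpha$. The opposite inequality follows from (16) with $\sigma=\nu=0$, together with (7). ∎

The role of the pressure can now be compared with the one it has in [1]. There it is replaced by a local term that only changes a coefficient in the equation for the density. Here its nonlocality is decisive. Without the pressure, advections with disjoint supports commute and the operator (10) vanishes. This is the situation of a scalar, which is merely rearranged and obeys a maximum principle.

With the pressure, two stirrings in separate places can move the energy of a swirl into an arbitrarily thin ring. Inequality (12) says that such concentration goes on until the nonlinearity competes with the advection, at velocity differences of order $\kappa\ell^{2\alpha-1}$. For $\alpha<1/2$ this threshold grows without bound as $\ell\to0$. The link between non-monotone exponents and unbounded velocities was pointed out by Frisch [14].

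In summary, for the Navier–Stokes equations with rough random advection, the transverse moments of high order have no finite inviscid limit. Neither (1) nor any other saturating law can hold for them at all orders. This remains true for $\kappa=\nu^{\theta/2}$, when the added terms drop out of the formal inviscid equations on which such closures rest.

The limits of the result are as follows. We prove nothing for $\kappa=0$. The order $N$ comes from a compactness argument and may lie far above the orders measured in [3], [4]. When $\kappa\to0$, the divergence may be carried by events whose probability vanishes with $\nu$. Theorems 1 and 3 are unconditional, whereas for $\sigma=1$ the existence of the inviscid states in Theorem 2 is a hypothesis.
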